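\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\lo}{\underline n}
\newcommand{\hi}{\overline n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[A constant loss threshold for Gaussian boson sampling]
{A Constant Loss Threshold for Gaussian Boson Sampling in Every Interferometer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

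\begin{abstract}
Let $m$ squeezed states enter an arbitrary $m$-mode interferometer, and let
each photon survive with probability $\eta$. We prove that there is a
constant $\eta_0>0$, depending only on the squeezing, such that for
$\eta\le\eta_0$ the photon counts can be sampled classically, within total
variation distance $\varepsilon$, in time
\[
\exp\bigl(O(\log^{12}(m/\varepsilon))\bigr).
\]
Thus no choice of interferometer gives an exponential quantum advantage below
a fixed transmission, although a constant fraction of the photons is detected.
The proof rests on a dimension-free theorem about matrices: the principal
submatrices of a contraction that have a large eigenvalue are witnessed by a
family of sets of only exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varrho$ be a centered Gaussian state of $m$ optical modes, with
annihilation operators $\hat a_1,\ldots,\hat a_m$. It is determined by the
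matrices
\[
H_{ij}=\tr(\varrho\,\hat a_i^\dagger\hat a_j),
\qquad
M_{ij}=\tr(\varrho\,\hat a_i\hat a_j).
\]
Write $\mathcal P_{\varrho,\eta}$ for the law of the photon counts
$(n_1,\ldots,n_m)$ when each photon is detected independently with probability
$\eta$. In the basic example, every input port of a unitary interferometer $U$
receives a squeezed vacuum of strength $r$, and
\[
H=\sinh^2(r)\,I,\qquad M=\sinh(r)\cosh(r)\,UU^T.
\]
Sampling from $\mathcal P_{\varrho,\eta}$ is the problem of \emph{Gaussian
boson sampling} \cite{Ham17}. The experiment \cite{Mad22} is of this type, with
all inputs squeezed and a structured network.

At $\eta=1$ the outcome probabilities are squared hafnians, or squared
permanents for two-mode squeezed inputs \cite{Gri22}. The argument that such
distributions are hard to sample goes back to Aaronson and Arkhipov
\cite{AA13} and relies on two conjectures. Koehler and Leung \cite{KL26} proved
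one of them, the anticoncentration of Gaussian permanents; see \cite{Pan26} for
hafnians. The argument tolerates little loss. It extends to a bounded or
logarithmic number of lost photons \cite{AB16,GOJ25}, and Aaronson and Brod
\cite{AB16} asked what happens when a constant fraction is lost.

The known simulation results are of two kinds. Those valid for every
interferometer require a vanishing transmission. The methods of
\cite{GRS19,OB18,QBQG20} allow $o(\sqrt m)$ surviving photons, and Lim
\cite{Lim26a} obtained the error $O(m\eta^3)$ for Gaussian boson sampling,
which allows $o(m^{2/3})$. Those valid at constant transmission, due to Go and
Jeong \cite{GJ26}, Lim \cite{Lim26b}, and Angrisani and Mhiri \cite{AM26},
require a Haar-random interferometer or a flatness hypothesis on the output
state. This leaves open whether a well-designed network can withstand an
arbitrary constant loss. We show that it cannot.

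\begin{theorem}[Constant loss threshold]\label{thm:main}
For all $0<\lo\le\hi$ there are a constant $\eta_0>0$ and a randomized
classical algorithm with the following property. Given any centered Gaussian
state $\varrho$ on $m$ modes with
\[
\lo I\preceq H\preceq\hi I,
\]
any $0<\eta\le\eta_0$, and any $0<\varepsilon<1/2$, the algorithm samples from
a law within total variation distance $\varepsilon$ of
$\mathcal P_{\varrho,\eta}$, in expected time
$\exp(O_{\lo,\hi}(\log^{12}(m/\varepsilon)))$.
\end{theorem}

The mean number of detected photons is at least $\eta\lo m$, which is linear in
$m$. Neither the squeezing nor the loss has to be uniform.

\begin{corollary}[Lossy networks]\label{cor:networks}
Fix $0<r_0\le r_1$ and $c>0$. There is $\eta_0>0$ such that the conclusion of
Theorem~\ref{thm:main} holds whenever the inputs are single-mode or two-mode
squeezed vacua with strengths in $[r_0,r_1]$, and the transfer matrix $T$ of
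the lossy network has all its singular values in $[c\sqrt\eta,\sqrt\eta]$ for
some $\eta\le\eta_0$.
\end{corollary}

\begin{proof}
The network acts as the contraction $T/\sqrt\eta$ followed by uniform loss.
After the contraction the state is centered and Gaussian, with
$c^2\sinh^2(r_0)I\preceq H\preceq\sinh^2(r_1)I$.
\end{proof}

The theorem has three limitations. The time is quasipolynomial rather than
polynomial. The constant $\eta_0$ is far below experimental transmissions. The
hypothesis on $H$ excludes empty input ports, unless they carry a fixed,
arbitrarily weak thermal background, and single-photon inputs are not treated.
We also make no claim about the remaining conjecture of \cite{AA13}, which
concerns the lossless problem.

\subsection{Proof motivation via the clicked modes}
Let $\Sigma$ be the normally ordered covariance matrix of the lossy state. If
$\Sigma\succeq0$, one can draw a Gaussian field $\alpha$ with covariance
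$\Sigma$ and then independent Poisson counts with means $|\alpha_j|^2$; this is
the phase-space method of \cite{RRC16}. For squeezed light, $\Sigma$ is
indefinite at every $\eta>0$.

A mode that registers no photon can, however, be integrated out exactly, and
doing so for all such modes changes $\Sigma$ by only $O(\eta^2)$. What matters
is the restriction $\Sigma_S$ to the sparse random set $S$ of modes that click.
Suppose that $\Sigma_S$ is block diagonal with small blocks, up to an error of
norm $\delta\eta$. Because of the loss, each block remains a valid quantum
covariance after a multiple $\beta I$, with $\beta\asymp\eta$, is removed from
it. Adding this multiple to the error term makes the latter positive definite.
The probability of the outcome is then a true Gaussian average of a product of
nonnegative weights, one for each block. Moving part of the diagonal across a
Gaussian integral is an idea of Barvinok \cite{Bar21}. Sampling mode by mode
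with auxiliary Gaussian variables appears in \cite{Que22}, and decomposition
into small clusters is used for noisy IQP circuits in \cite{RWL25}.

The main difficulty is to find the blocks. The usual bounds for a random
principal submatrix of a contraction either require density $O(1/\log m)$
\cite{Tro08a} or require all entries to be polylogarithmically small
\cite{BT91,Tro08b}. At constant density a general contraction does have random
submatrices of large norm, and there are obstructions at every scale. The key
fact is that these obstructions are never numerous.

\begin{theorem}[Spectral witnesses]\label{thm:witness}
For every $0<\delta<1$ there is $A=A(\delta)$ with the following property. For
every real symmetric matrix $W$ with $\|W\|\le1$, indexed by a finite set $V$,
there is a family $\mathcal B$ of nonempty subsets of $V$ such that:
\begin{enumerate}
\item[(a)] for each $s$, every $v\in V$ lies in at most $A^s$ members of size
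$s$;
\item[(b)] every $T\subseteq V$ with $\lambda_{\max}(W_T)>\delta$ contains a
member $B$ with $\lambda_{\max}(W_B)>\delta/2$.
\end{enumerate}
The members of size at most $s$ can be listed in time $A^s|V|^{O(1)}$.
\end{theorem}

The bound in (a) is the one satisfied by connected sets in a graph of bounded
degree. Percolation arguments therefore become available for matrices that have
no geometry. The proof follows the scheme of the container method
\cite{BMS15,ST15}, with fingerprints drawn by Maurey's sampling argument
\cite{Pis81}. A top eigenvector is not suitable for this scheme, since its mass
can be spread over many dyadic scales. We replace it by the solution of a
penalized min--max problem, whose optimality conditions control all scales at
once.

Section~\ref{sec:phase} collects the facts we need about Gaussian states.
Section~\ref{sec:witness} proves Theorem~\ref{thm:witness}.
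Section~\ref{sec:clusters} deduces the block decomposition of a random
submatrix. Section~\ref{sec:sampler} constructs the sampler and proves
Theorem~\ref{thm:main}.

\subsection{Notation}
Norms are Euclidean norms and operator norms unless marked otherwise. For a
vector $z$ and an index set $D$, $z_D$ is $z$ with the coordinates outside $D$
set to zero. For a matrix $W$, $W_{X,Y}$ is the submatrix with rows $X$ and
columns $Y$, and $W_X=W_{X,X}$. We identify $\C^m$ with $\R^{2m}$, so that each
mode indexes two real coordinates. Time is counted in operations on real
numbers, including square roots, exponentials, and draws of uniform and
Gaussian variables.

\section{Phase-space form of the counting law}\label{sec:phase}

For a real symmetric matrix $\Theta$, not necessarily positive, and a
polynomial $Q(\alpha)$, put
\[
\langle Q\rangle_\Theta
=\exp\bigl(\tfrac12\nabla^T\Theta\nabla\bigr)Q\,\big|_{\alpha=0}.
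\]
If $\|\Theta\|\le1/8$, $\Delta$ is a complex diagonal matrix with
$\|\Delta\|\le3$, and $t$ is a real vector, extend this by
\begin{equation}\label{eq:formal}
\bigl\langle Q\,e^{\ii t^T\alpha-\alpha^T\Delta\alpha}\bigr\rangle_\Theta
=\det(I+2\Delta\Theta)^{-1/2}e^{-t^T\Theta't/2}
\langle Q(\cdot+\ii\Theta't)\rangle_{\Theta'},
\qquad
\Theta'=\Theta(I+2\Delta\Theta)^{-1}.
\end{equation}
For $\Theta,\Delta\succeq0$ these are ordinary Gaussian expectations. They are
analytic in $\Theta$ and $\Delta$, so the usual identities, such as
differentiation in $\Delta$, remain valid.

We use three standard facts \cite{MW95,Wee12}. First, a Hermitian $H$ and a
symmetric $M$ come from a Gaussian state if and only if
\begin{equation}\label{eq:physical}
\begin{pmatrix}I+H^T&M\\ \overline M&H\end{pmatrix}\succeq0.
\end{equation}
Second, loss replaces $(H,M)$ by $(\eta H,\eta M)$. Let $\Sigma$ be the real
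symmetric $2m\times2m$ matrix with
$\langle\overline\alpha_i\alpha_j\rangle_\Sigma=\eta H_{ij}$ and
$\langle\alpha_i\alpha_j\rangle_\Sigma=\eta M_{ij}$. By Wick's theorem, the
normally ordered moments of the lossy state are given by
$\langle\cdot\rangle_\Sigma$. Third, when $\|\Sigma\|\le1/8$, the counts in the
first $i$ modes have the law
\begin{equation}\label{eq:counts}
\Pp(n_1,\ldots,n_i)
=\Bigl\langle\prod_{j\le i}
\frac{|\alpha_j|^{2n_j}}{n_j!}e^{-|\alpha_j|^2}\Bigr\rangle_\Sigma.
\end{equation}

Assume from now on that $\lo I\preceq H\preceq\hi I$, and set
\[
b=\hi+1,\qquad \beta=\eta\lo/4.
\]
Condition \eqref{eq:physical} gives $\|M\|\le b$. The matrix $\Sigma$ is
unitarily equivalent to
$\frac\eta2\left(\begin{smallmatrix}H^T&M\\ \overline M&H\end{smallmatrix}\right)$,
so $\|\Sigma\|\le b\eta$.

\begin{lemma}[Slack created by loss]\label{lem:slack}
Suppose $\eta\le\lo/(2b^2)$. For every set $C$ of modes and all integers
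$n_j\ge0$,
\begin{equation}\label{eq:fC}
f_C(\xi):=\Bigl\langle\prod_{j\in C}
\frac{|\xi_j+\alpha_j|^{2n_j}}{n_j!}\Bigr\rangle_{\Sigma_C-\beta I}\ge0
\qquad(\xi\in\C^C).
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\Sigma-\beta I$ corresponds to the pair $H'=\eta H-2\beta I$,
$M'=\eta M$. Since $H'\succeq(\eta\lo/2)I\succeq\|M'\|^2I$, this pair satisfies
\eqref{eq:physical} and defines a state $\varrho'$. Hence
$f_C(\xi)=\tr(\varrho'O^\dagger O)$, where
$O=\prod_{j\in C}(\hat a_j+\xi_j)^{n_j}/\sqrt{n_j!}$.
\end{proof}

\begin{lemma}[Sparsity of the clicks]\label{lem:sparse}
Let $S=\{j:n_j\ge1\}$ under $\mathcal P_{\varrho,\eta}$. For every set $B$ of
modes, every mode $j$, and every integer $L\ge1$,
\[
\Pp(B\subseteq S)\le(4b\eta)^{|B|},
\qquad
\Pp(n_j\ge L)\le(2b\eta)^L.
\]
\end{lemma}

\begin{proof}
Let $k=|B|$, and let $(\lambda_l,e_l)$ be the eigenpairs of $\Sigma_B$. Then
$\langle\cdot\rangle_{\Sigma_B}$ is the expectation at the complex point
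$\sum_l\sqrt{\lambda_l}\,g_le_l$, where the $g_l$ are independent standard real
Gaussians. At this point the polynomials $|\alpha_j|^2$, $j\in B$, have moduli
summing to at most $b\eta\sum_lg_l^2$. By the arithmetic--geometric mean
inequality,
\[
\Pp(B\subseteq S)\le\E\prod_{j\in B}n_j
=\Bigl\langle\prod_{j\in B}|\alpha_j|^2\Bigr\rangle_\Sigma
\le(b\eta/k)^k\,\E(\chi^2_{2k})^k\le(4b\eta)^k.
\]
In the same way,
$\E\binom{n_j}L=\langle|\alpha_j|^{2L}\rangle_\Sigma/L!\le(2b\eta)^L$.
\end{proof}

\section{Counting spectral witnesses}\label{sec:witness}

Fix $\delta$, $W$, and a set $T$ with $\lambda_{\max}(W_T)>\delta$. Throughout
this section, implied constants depend only on $\delta$. We first select a set
$B\subseteq T$. We then show that, given any one of its elements, $B$ can be
described with $O(|B|)$ bits.

\subsection{A penalized eigenvector}
Put $K=1+8/\delta$ and $\Phi(t)=Kt^2+|t|^{4/3}$. For $z,x\in\R^V$, define
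\[
\cL(z,x)=(z+x)^TW(z+x)+\sum_{u\in V}\Phi(x_u),
\qquad
F(z)=\min_x\cL(z,x).
\]
The function $\cL$ is strongly convex in $x$. Hence the minimizer $x$ is
unique, and $F$ is differentiable with gradient $2W(z+x)$. Moreover,
\begin{equation}\label{eq:Fbounds}
z^TWz-\tfrac\delta8\|z\|^2\le F(z)\le z^TWz.
\end{equation}
Let $\psi(t)=\delta/(8\log(e+t))$. For nonzero $z$ supported in $T$, set
\[
J(z)=\frac{F(z)-|\supp z|}{\|z\|^2}+\psi(\|z\|^2).
\]

This function attains its maximum. Indeed, let $F_\infty$ be the quadratic form
obtained by omitting the term $|t|^{4/3}$ from $\Phi$. It satisfies the lower
bound in \eqref{eq:Fbounds}, so its largest Rayleigh quotient $\lambda_\infty$
on $\R^T$ exceeds $7\delta/8$. For fixed $V$ we have
$0\le F-F_\infty=O_V(\|z\|^{4/3})$, and therefore
$\limsup J\le\lambda_\infty$ as $\|z\|\to\infty$. On the other hand,
$J>\lambda_\infty$ far out along a top eigenvector of $F_\infty$, because
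$\psi$ decays only logarithmically. Finally, $J$ is upper semicontinuous and
tends to $-\infty$ at $0$.

Fix a maximizer $z$ and the corresponding minimizer $x$, and write
\[
B=\supp z,\qquad s=|B|,\qquad y=z+x,\qquad h=Wy,\qquad
\lambda=\frac{F(z)-s}{\|z\|^2}.
\]
Then $\lambda>3\delta/4$, so $\lambda_{\max}(W_B)>\delta/2$ by
\eqref{eq:Fbounds}. Maximality says that every $z'$ supported in $T$, including
$z'=0$, satisfies
\begin{equation}\label{eq:max}
F(z')-|\supp z'|
\le\bigl(\lambda+\psi(\|z\|^2)-\psi(\|z'\|^2)\bigr)\|z'\|^2.
\end{equation}

\begin{lemma}[Optimality conditions]\label{lem:opt}
For every $u\in V$,
\begin{equation}\label{eq:hx}
h_u=-\operatorname{sgn}(x_u)\bigl(K|x_u|+\tfrac23|x_u|^{1/3}\bigr),
\qquad
|z_u|+|y_u|\lesssim|x_u|.
\end{equation}
For $u\in B$ we have $|z_u|\ge1/2$ and $|x_u|\gtrsim1$. Finally,
\begin{equation}\label{eq:43}
\sum_{u\in V}|x_u|^{4/3}\le3s.
\end{equation}
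\end{lemma}

\begin{proof}
The formula for $h$ is stationarity in $x$. Stationarity of $J$ in the
coordinates of $B$ gives $h_u=\mu z_u$ for $u\in B$, where
$\mu=\lambda-\|z\|^2\psi'(\|z\|^2)\ge\lambda$. Consequently,
\[
F(z)=z^Th+x^Th+\sum_u\Phi(x_u)=\mu\|z\|^2+\tfrac13\sum_u|x_u|^{4/3}.
\]
Since also $F(z)=\lambda\|z\|^2+s$, this proves \eqref{eq:43}. Together with
\eqref{eq:Fbounds}, it shows that $\mu\le1$.

The function $\cL(z,x)+2\|z\|^2$ is jointly convex, because its quadratic part
equals
\[
(z+x)^T(W+I)(z+x)+\|z-x\|^2+(K-2)\|x\|^2.
\]
Hence $F+2\|\cdot\|^2$ is convex. If $z'$ is obtained by deleting a coordinate
$u\in B$, it follows that
\[
F(z')\ge F(z)-2h_uz_u-2z_u^2\ge F(z)-4z_u^2.
\]
Comparison with \eqref{eq:max} gives $4z_u^2\ge1$. Thus
$|h_u|\ge3\delta/8$ on $B$, which forces $|x_u|\gtrsim1$, and then
$|z_u|=|h_u|/\mu\lesssim|x_u|$.
\end{proof}

The bound \eqref{eq:43} is the purpose of the term $|t|^{4/3}$. It limits the
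number of coordinates of $y$ and of $h=Wy$ above every threshold. The purpose
of $\psi$ is to prevent a small part of $z$ from being isolated from the rest.
To state this, put
\[
\omega(g,t)=g^2\min\{1,\,|t|^{2/3}+g^2\}.
\]

\begin{lemma}[Splitting]\label{lem:split}
For $D\subseteq V$, let $a=(Wy_{D^c})_D$ and $g=(Wy_D)_{D^c}$. Then
\[
\bigl(\psi(\|z_D\|^2)-\psi(\|z\|^2)\bigr)\|z_D\|^2
\lesssim|y_D^Ta|+\|a\|^2+\sum_{u\notin D}\omega(g_u,x_u).
\]
\end{lemma}

\begin{proof}
For arbitrary $z',x'$, let $\rho=\frac12\nabla_x\cL(z',x')$. The second
derivative of $|t|^{4/3}$ is $\frac49|t|^{-2/3}$, so for every $d\in\R^V$,
\[
\cL(z',x'+d)-\cL(z',x')
\ge\sum_u\Bigl(2\rho_ud_u+d_u^2
+\frac{2d_u^2}{9(|x'_u|+|d_u|)^{2/3}}\Bigr).
\]
Each summand is at least $-\rho_u^2$. Separating the cases $|d_u|\le|x'_u|$ and
$|d_u|>|x'_u|$ shows that it is also at least
$-O(\rho_u^2|x'_u|^{2/3}+\rho_u^4)$. Therefore
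\[
F(z')\ge\cL(z',x')-O\Bigl(\sum_u\omega(\rho_u,x'_u)\Bigr).
\]
At $(z_D,x_D)$ we have $\rho=g-a$, and at $(z_{D^c},x_{D^c})$ we have
$\rho=a-g$. The values of $\cL$ at these two points sum to $F(z)-2y_D^Ta$.
Hence
\[
F(z_D)+F(z_{D^c})\ge F(z)-2y_D^Ta
-O\Bigl(\|a\|^2+\sum_{u\notin D}\omega(g_u,x_u)\Bigr).
\]
On the other hand, adding \eqref{eq:max} for $z_D$ and $z_{D^c}$ gives
\[
F(z_D)+F(z_{D^c})
\le F(z)-\bigl(\psi(\|z_D\|^2)-\psi(\|z\|^2)\bigr)\|z_D\|^2.\qedhere
\]
\end{proof}

\subsection{The local alternative}
Let $Y(\theta)=\{u:|x_u|\ge\theta\}$. Below, $\gamma_0>0$ is a sufficiently
small constant depending only on $\delta$. In particular,
$B\subseteq Y(\gamma_0)$. For $0<\gamma\le\gamma_0$, set
\[
t=\log(1/\gamma),\qquad R=\lceil t^7\rceil,\qquad
\tau=\gamma^{30},\qquad Y=Y(\gamma^{27}).
\]
Call a pair $u,u'$ \emph{heavy} if $|W_{uu'}|\ge\tau$, and \emph{light}
otherwise. The heavy pairs form a graph of degree at most $\tau^{-2}$, which
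depends only on $W$ and $\gamma$. Let $\cN(v,k)$ be the ball of radius $k$
about $v$ in this graph. For $u\in V$, define
\[
\ell_u=\sum_{\substack{u'\in Y\\ uu'\text{ light}}}W_{uu'}^2,
\qquad
\sigma_u=\sum_{\substack{u'\in Y\\ uu'\text{ light}}}W_{uu'}y_{u'}.
\]
Lemma~\ref{lem:opt} gives
\begin{equation}\label{eq:Ybounds}
|Y|\le3\gamma^{-36}s,\qquad
\|y_Y\|_1\lesssim\gamma^{-9}s,\qquad
\|y_{Y^c}\|^2\lesssim\gamma^{18}s.
\end{equation}

\begin{lemma}[Local alternative]\label{lem:local}
Every $v\in Y(\gamma)$ satisfies at least one of the following:
\begin{enumerate}
\item[(i)] $\sum_{u\in Y\cap\cN(v,2R)}|x_u|^{4/3}\ge\gamma^{-2}$;
\item[(ii)] $\|z_{\cN(v,R)}\|^2>\|z\|^2/2$;
\item[(iii)] some $u\in\cN(v,R)$ has $\ell_u\ge\gamma^{17}$ or
$|\sigma_u|\ge\gamma^6$;
\item[(iv)] some $u\in\cN(v,R)$ has $|(Wy_{Y^c})_u|\ge\gamma^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that all four fail. We find a set $D$ violating
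Lemma~\ref{lem:split}. Write $\nu(D)=\sum_{u\in D}(x_u^2+|x_u|^{4/3})$ and
$\zeta=t^{-5}$. The failure of (i) gives
\begin{equation}\label{eq:uncrowded}
\nu(Y\cap\cN(v,2R))\le2\gamma^{-3},
\qquad
\|y_{Y\cap\cN(v,2R)}\|_1\lesssim\gamma^{-11}.
\end{equation}
Let $D_k=Y(\gamma^6)\cap\cN(v,k)$. Since $\nu(D_0)\ge\gamma^{4/3}$ and
$(1+\zeta)^{\lfloor R/2\rfloor}>\gamma^{-5}$, there is $k\le R-2$ with
\[
\nu(D_{k+2})\le(1+\zeta)\nu(D_k).
\]
Put $D=D_k$ and $\nu=\nu(D)$, and define $a,g$ as in Lemma~\ref{lem:split}.
Note that $|D|\le\gamma^{-10}$, that $\gamma^2\le\zeta\nu$, and that
$\|g\|^2\le\|y_D\|^2\lesssim\nu$.

\emph{The incoming field.}
Let $y'$ be the restriction of $y$ to $(Y\cap\cN(v,k+2))\setminus D$, and let
$h'=Wy'$. The coordinates in $D_{k+2}\setminus D$ contribute $O(\zeta\nu)$ to
$\|y'\|^2$. The other coordinates have $x_u^2\le\gamma^4|x_u|^{4/3}$ and
contribute $O(\gamma^2)$. Thus $\|h'\|^2\lesssim\zeta\nu$.

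If $u\in\cN(v,k+1)$, then every pair joining $u$ to the complement of
$\cN(v,k+2)$ is light. By \eqref{eq:uncrowded}, the field at $u$ produced by
$Y\setminus\cN(v,k+2)$ therefore equals $\sigma_u+O(\tau\gamma^{-11})$. Since
(iii) and (iv) fail,
\begin{equation}\label{eq:field}
|h_u-(Wy_D)_u-h'_u|\le3\gamma^6
\qquad(u\in\cN(v,k+1)).
\end{equation}
Consequently,
\begin{equation}\label{eq:a}
\|a\|^2\lesssim\|h'\|^2+|D|\gamma^{12}\lesssim\zeta\nu,
\qquad
|y_D^Ta|\lesssim\sqrt\zeta\,\nu.
\end{equation}

\emph{The outgoing field.}
We claim that $\sum_{u\notin D}\omega(g_u,x_u)\lesssim\zeta\nu$. First let
$u\notin\cN(v,k+1)$. All pairs between $u$ and $D$ are light, so
$|g_u|\lesssim\gamma^{19}$. If $|x_u|<\gamma^6$, then
$\omega(g_u,x_u)\lesssim\gamma^4g_u^2$. The remaining such $u$ lie in $Y$, and
by Cauchy--Schwarz their total contribution is at most
\[
\|y_D\|^2\sum_{u'\in D}\ell_{u'}\lesssim\gamma^7\nu.
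\]
Now let $u\in\cN(v,k+1)\setminus D$. By \eqref{eq:field},
$|g_u|\le|h_u|+|h'_u|+3\gamma^6$. If $|h'_u|\ge|h_u|+\gamma^6$, then
$\omega(g_u,x_u)\lesssim(h'_u)^2$. Otherwise $|g_u|\lesssim|h_u|+\gamma^6$, and
\eqref{eq:hx} leaves two possibilities.
\begin{itemize}
\item If $|x_u|<\gamma^6$, then $|g_u|\lesssim\gamma^2$, so
$\omega(g_u,x_u)\lesssim\gamma^4g_u^2$.
\item If $|x_u|\ge\gamma^6$, then $u\in D_{k+2}\setminus D$ and
$|g_u|\lesssim|x_u|+|x_u|^{1/3}$, so $\omega(g_u,x_u)\lesssim\nu(\{u\})$.
\end{itemize}
Summing these bounds proves the claim.

\emph{The contradiction.}
Pairing the formula for $h$ in \eqref{eq:hx} with $x_D$ gives
\[
K\|x_D\|^2+\tfrac23\sum_{u\in D}|x_u|^{4/3}
=-x_D^T(Wy_D+a)\le\|x_D\|\bigl(\|x_D\|+\|z_D\|+\|a\|\bigr).
\]
Hence $\nu\lesssim\|z_D\|^2+\|a\|^2$, and \eqref{eq:a} yields
$\nu\lesssim\|z_D\|^2$. In particular $D$ meets $B$, so
$1/4\le\|z_D\|^2\lesssim\gamma^{-3}$. Since (ii) fails,
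\[
\psi(\|z_D\|^2)-\psi(\|z\|^2)
\ge\psi(\|z_D\|^2)-\psi(2\|z_D\|^2)\gtrsim t^{-2}.
\]
Lemma~\ref{lem:split} now gives $t^{-2}\lesssim\sqrt\zeta=t^{-5/2}$, which is
false when $\gamma_0$ is small.
\end{proof}

\subsection{Containers}
For very small $\gamma$, the local alternative confines $Y(\gamma)$ to a single
ball.

\begin{lemma}[Initial container]\label{lem:initial}
If $\gamma\le\gamma_0$ and $3s<\gamma^{-2}$, then
$Y(\gamma)\subseteq\cN(v,2R)$ for every $v\in B$.
\end{lemma}

\begin{proof}
Alternative (i) is impossible by \eqref{eq:43}. By \eqref{eq:Ybounds}, we have
$\ell_u\le\gamma^{22}$, $|\sigma_u|\lesssim\gamma^{19}$, and
$\|y_{Y^c}\|\lesssim\gamma^8$. This excludes (iii) and (iv). So (ii) holds at
every point of $Y(\gamma)$, and any two of the corresponding balls intersect.
\end{proof}

For larger $\gamma$, a sample of size $O(\gamma s)$ locates $Y(\gamma)$. Given
sets $G,E\subseteq V$ and a vector $\hat y$ supported in $G$, define
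\begin{align*}
Z&=G\cup\Bigl\{u:\sum_{u'\in G}W_{uu'}^2\ge\tau^2\Bigr\}
\cup\bigl\{u:|(W\hat y)_u|\ge\gamma^6/2\bigr\},\\
\cK_\gamma(G,\hat y,E)&=E\cup\bigcup_{u\in Z}\cN(u,2R).
\end{align*}
Apart from its arguments, this set depends only on $W$ and $\gamma$.

\begin{lemma}[Fingerprints]\label{lem:finger}
Suppose $\gamma\le\gamma_0$ and $s\ge\gamma^{-4}$. There are sets
$G,E\subseteq Y(\gamma^{27})$ of size $O(\gamma s)$ and a vector
$\hat y\in\gamma^8\Z^G$ with $\|\hat y\|_1\le\gamma^{-40}s$ such that
\[
Y(\gamma)\subseteq\cK_\gamma(G,\hat y,E),
\qquad
|\cK_\gamma(G,\hat y,E)|\le s\,e^{t^9}.
\]
\end{lemma}

\begin{proof}
Put each $u\in Y$ in $G$ independently with probability
\[
q_u=\min\{1,\gamma|x_u|^{4/3}\}\ge\gamma^{37}.
\]
For $u\in G$, let $\hat y_u$ be an independent unbiased rounding of $y_u/q_u$
to an adjacent multiple of $\gamma^8$. Then $\E\hat y=y_Y$. If $q_u<1$, then
$|x_u|<\gamma^{-3/4}$, so $y_u^2/q_u\lesssim\gamma^{-3/2}$. Therefore
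\begin{equation}\label{eq:var}
\operatorname{Var}\hat y_u\le O(\gamma^{-3/2})+\gamma^{16}
\qquad(u\in Y).
\end{equation}
Let $E$ be the set of points of $Y(\gamma)$ at distance greater than $2R$ from
$Z$. The required inclusion then holds by definition.

We bound $\E|E|$ by applying Lemma~\ref{lem:local} to each $v\in Y(\gamma)$. If
(i) holds, then $G$ meets $\cN(v,2R)$ except with probability $e^{-1/\gamma}$.
Suppose that (i) fails. Then (ii) fails as well, since
$\|z_{\cN(v,R)}\|^2\lesssim\gamma^{-3}$ while
$\|z\|^2\ge s/4\ge\gamma^{-4}/4$.

Suppose that (iii) holds at $u$. If $\ell_u\ge\gamma^{17}$, consider the sum of
$W_{uu'}^2$ over the light pairs with $u'\in G$. Its mean is at least
$\gamma^{54}$, and its independent terms are at most $\tau^2=\gamma^{60}$. By
Chebyshev's inequality, $u\in Z$ except with probability $4\gamma^6$. If
instead $\ell_u<\gamma^{17}$ and $|\sigma_u|\ge\gamma^6$, consider the sum of
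$W_{uu'}\hat y_{u'}$ over the light pairs. Its mean is $\sigma_u$ and, by
\eqref{eq:var}, its variance is $O(\gamma^{15})$. So its modulus is at least
$\gamma^6/2$ except with probability $O(\gamma^3)$. In that event $u\in Z$:
either $u$ forms a heavy pair with a point of $G$, or this sum equals
$(W\hat y)_u$.

It remains to count the points $v$ for which (iv) holds and (i) fails. By
\eqref{eq:Ybounds}, only $O(\gamma^6s)$ points $u$ have
$|(Wy_{Y^c})_u|\ge\gamma^6$. Each such $u$ serves at most $\gamma^{-10/3}$
points $v$, because these points lie within distance $2R$ of one another and
each has $|x_v|^{4/3}\ge\gamma^{4/3}$. Since
$|Y(\gamma)|\le3\gamma^{-4/3}s$, we conclude that $\E|E|\lesssim\gamma s$.

We also have $\E|G|\le3\gamma s$, and \eqref{eq:Ybounds} and \eqref{eq:var}
give $\E\|\hat y\|_1+\E\|\hat y-y\|^2\lesssim\gamma^{-38}s$. By Markov's
inequality, some outcome has $|G|,|E|\lesssim\gamma s$ and
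$\|\hat y\|_1,\|\hat y-y\|^2\le\gamma^{-40}s$. For this outcome,
\[
|Z|\le|G|(1+\tau^{-2})
+\#\{u:|h_u|\ge\gamma^6/4\}+16\gamma^{-12}\|\hat y-y\|^2.
\]
The middle term is $O(\gamma^{-24}s)$ by \eqref{eq:hx} and \eqref{eq:43}. Thus
$|Z|\lesssim\gamma^{-60}s$. A ball of radius $2R$ has at most $e^{O(t^8)}$
points, which proves the bound on the size of the container.
\end{proof}

\subsection{Encoding the witness}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
Let $\gamma_j=\gamma_0^{27^j}$ and $t_j=\log(1/\gamma_j)$. Given $s$, let $j_*$
be the least $j\ge0$ with $\gamma_j^{-4}>s$. A \emph{code of size $s$ rooted at
$v$} consists of the following choices.

Start from the ball $\cK_{j_*}=\cN(v,2R)$ defined with the parameter
$\gamma=\gamma_{j_*}^4$. It has at most $s\exp(t_{j_*}^9)$ points. For
$j=j_*-1,\ldots,0$, choose sets $G,E\subseteq\cK_{j+1}$ and a vector $\hat y$
obeying the bounds of Lemma~\ref{lem:finger} at $\gamma=\gamma_j$, including
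the bound on the size of the container, and put
\[
\cK_j=\cK_{\gamma_j}(G,\hat y,E).
\]
Finally, choose a subset of $\cK_0$ of size $s$. This subset is the output of
the code.

At step $j$, the sets $G,E$ have size at most some $k\asymp\gamma_js$, and they
lie in a set of size at most $s\exp(27^9t_j^9)$. The integer vector
$\gamma_j^{-8}\hat y$ has at most $k$ coordinates and $\ell^1$ norm at most
$\gamma_j^{-48}s$. So there are at most $\exp(O(\gamma_jt_j^9s))$ choices at
this step. The final subset can be chosen in at most $2^{|\cK_0|}=e^{O(s)}$
ways. Since $\sum_j\gamma_jt_j^9<\infty$, there are $e^{O(s)}$ codes of size $s$
rooted at $v$.

Let $\mathcal B$ consist of the nonempty sets that are, for each of their
elements $v$, the output of a code rooted at $v$. This family satisfies (a),
and it can be listed in the stated time by enumerating the codes.

For (b), take the set $B\subseteq T$ constructed above and any $v\in B$.
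Lemma~\ref{lem:initial} gives $Y(\gamma_{j_*})\subseteq\cK_{j_*}$. If
$Y(\gamma_{j+1})\subseteq\cK_{j+1}$, then Lemma~\ref{lem:finger} provides an
allowed choice with $Y(\gamma_j)\subseteq\cK_j$. At the end,
$B\subseteq Y(\gamma_0)\subseteq\cK_0$. Hence $B\in\mathcal B$.
\end{proof}

\section{Block decomposition of random submatrices}\label{sec:clusters}

Fix $0<\delta<1$ and a real symmetric $2m\times2m$ matrix $W$ with
$\|W\|\le1$. We index it by modes, so each $W_{ij}$ is a $2\times2$ block.

\begin{lemma}[Witnesses for cuts]\label{lem:cuts}
There are $A=A(\delta)\ge2$ and a family $\mathcal W$ of nonempty subsets of
$[m]$ with the following properties. Every mode lies in at most $A^s$ members
of size $s$. If $X,Y$ are disjoint and $\|W_{X,Y}\|>\delta$, then some member
$B\subseteq X\cup Y$ contains modes $i\in X$ and $j\in Y$ with
$\|W_{ij}\|>\delta/(2|B|)$. The members of size at most $s$ can be listed in
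time $A^sm^{O(1)}$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:witness} to
$\left(\begin{smallmatrix}0&W\\W&0\end{smallmatrix}\right)$, in which each mode
owns four indices. Replace each member by the set of modes that it involves.
This changes its size by a factor of at most four, so the counting and listing
bounds persist with a larger $A$. Given $X,Y$, let $T$ consist of the indices of
$X$ in the first copy and those of $Y$ in the second. The resulting member $B$
has $\|W_{X\cap B,Y\cap B}\|>\delta/2$, and this norm is at most $|B|$ times
the largest norm of a block.
\end{proof}

Let $L$ be an integer larger than a constant $L_0(\delta)$, and put
$s_*=\lfloor\log L/\log(4A)\rfloor$. Call a member of $\mathcal W$ \emph{small}
if its size is at most $s_*$, and \emph{large} if its size lies in $(s_*,L]$.

Given $S\subseteq[m]$, go through the large members contained in $S$ in
increasing order of their largest element, breaking ties lexicographically.
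Keep each one that is disjoint from those already kept, and let $U$ be the
union of the kept members. Link two modes $i,j\in S$ if
\begin{itemize}
\item they lie in a common small member contained in $S$, or in a common kept
member; or
\item one of them lies in $U$ and $\|W_{ij}\|>\delta/(2L)$.
\end{itemize}
The \emph{clusters} of $S$ are the connected components of these links. If
$i>\max S$, then passing from $S$ to $S\cup\{i\}$ removes no link, and every
new link lies in the cluster of $i$. Therefore:
\begin{equation}\label{eq:online}
\text{every cluster of $S\cup\{i\}$ that does not contain $i$ is a cluster of
$S$.}
\end{equation}
Call $S$ \emph{good} if each cluster has at most $L^{11}$ modes and
\[
\Bigl\|W_S-\bigoplus_CW_C\Bigr\|\le6\delta,
\]
where the sum is over the clusters. The empty set is good.

\begin{proposition}[Spectral shattering]\label{prop:shatter}
There is $p=p(\delta)>0$ such that the following holds. If a random set
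$S\subseteq[m]$ satisfies $\Pp(B\subseteq S)\le p^{|B|-1}$ for every $B$, then
\[
\Pp(S\text{ is not good})\le3me^{-L}/p.
\]
\end{proposition}

\begin{proof}
\emph{The norm.}
For small $p$, the probability that $S$ contains a member of size greater than
$L$ is at most $p^{-1}m\sum_{s>L}(Ap)^s\le me^{-L}/p$. Suppose that it contains
none. Let $X$ be a union of clusters and $Y=S\setminus X$.

If $\|W_{X\setminus U,Y\setminus U}\|>\delta$, then Lemma~\ref{lem:cuts} gives
a member that is disjoint from $U$ and meets both $X$ and $Y$. It is not large,
since it would then have been kept. It is not small, since it would then lie in
one cluster. This is a contradiction. If $\|W_{X\cap U,Y}\|>\delta$, the lemma
gives $i\in X\cap U$ and $j\in Y$ with $\|W_{ij}\|>\delta/(2L)$. These modes are
linked, which is again a contradiction. The same applies with $X$ and $Y$
exchanged. Hence $\|W_{X,Y}\|\le3\delta$.

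Now put each cluster in $X$ independently with probability $1/2$. The matrix
$W_S-\bigoplus_CW_C$ is twice the mean of the symmetric matrix with
off-diagonal blocks $W_{X,Y}$ and $W_{Y,X}$. Its norm is therefore at most
$6\delta$.

\emph{Neighborhoods.}
We assign a deterministic set $N(B)\supseteq B$ to every small or large member
$B$. If $B$ is small, let $N(B)$ be the union of the members of size at most
$|B|$ that meet $B$. If $B$ is large, add to $B$ all $j$ with
$\|W_{ij}\|>\delta/(2L)$ for some $i\in B$.

The members of size at most $s$ through a given mode cover at most $(4A)^s$
modes. Each $i$ has at most $8L^2/\delta^2$ partners $j$ with
$\|W_{ij}\|>\delta/(2L)$. Also $(4A)^{|B|}\le L$ for small $B$, while
$(4A)^{|B|}>L$ for large $B$. It follows that
\[
|N(B)|\le\min\{L^4,(4A)^{4|B|}\},
\qquad
\#\{B:|B|=s,\ j\in N(B)\}\le(4A)^{4s}A^s.
\]
For small enough $p$, we obtain
\begin{equation}\label{eq:branch}
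\sum_{B:\,j\in N(B)}p^{|B|/2}|N(B)|\le e^{-1}
\qquad(j\in[m]).
\end{equation}

Choose disjoint small members contained in $S$ greedily, in decreasing order of
size. These, together with the kept large members, are the \emph{nodes}. Every
small member contained in $S$ meets a small node at least as large as itself.
So both ends of every link lie in $N(B)$ for some node $B$. Call two nodes
adjacent when their sets $N(B)$ intersect. A cluster with more than one mode is
then covered by the sets $N(B)$ of a connected family of nodes. Each mode lies
in at most two nodes, so for distinct $B_1,\ldots,B_k$,
\begin{equation}\label{eq:nodes}
\Pp(B_1,\ldots,B_k\text{ are nodes})\le p^{-1}\prod_{l\le k}p^{|B_l|/2}.
\end{equation}

\emph{The cluster sizes.}
By \eqref{eq:branch} and \eqref{eq:nodes}, the expected number of paths of $L$
distinct nodes is at most $me^{-L}/p$. Suppose that there is no such path. We
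finish with a tree-graph count in the manner of \cite{AN84}.

Given a sequence of $L$ nodes from a connected family, repetitions allowed,
build a tree by joining each node in turn to the current tree along a shortest
path. The tree has at most $L^2$ nodes. Each step is described by a node of the
current tree, followed either by nothing or by a mode in its set $N(B)$ and a
path of new nodes. These descriptions determine the sequence. By
\eqref{eq:branch} and \eqref{eq:nodes}, the expected number of descriptions
consisting of nodes is at most
\[
p^{-1}m\Bigl(L^2\Bigl(1+L^4\sum_{k\ge1}e^{-k}\Bigr)\Bigr)^L
\le p^{-1}m\bigl(L^2(1+L^4)\bigr)^L.
\]
A connected family of $k$ nodes yields $k^L$ sequences. By Markov's inequality,
outside a further event of probability $me^{-L}/p$, every connected family has
at most $eL^2(1+L^4)$ nodes. Every cluster then has at most
$eL^6(1+L^4)\le L^{11}$ modes.
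\end{proof}

\section{The sampler}\label{sec:sampler}

Apply Section~\ref{sec:clusters} with
\[
W=\frac{\Sigma}{b\eta},\qquad \delta=\frac{\lo}{96b},
\]
let $p$ be given by Proposition~\ref{prop:shatter}, and define
\[
\eta_0=\min\Bigl\{\frac{\lo}{64b^2},\frac p{4b}\Bigr\}.
\]
Assume $\eta\le\eta_0$. In particular, $\|\Sigma\|\le1/64$.

\subsection{Positive representations}
Let $P_i$ be the projection onto the first $i$ modes, and put
\[
\Sigma^{(i)}=\Sigma(I+2P_i\Sigma)^{-1},
\qquad
Z_i=\det(I+2P_i\Sigma)^{-1/2}.
\]
Then $\|\Sigma^{(i)}-\Sigma\|\le4\|\Sigma\|^2\le\beta/4$. Let
$n=(n_1,\ldots,n_i)$ have a good support $S$, and set
\[
\kappa=\bigoplus_C(\Sigma_C-\beta I),
\qquad
\Lambda=\Sigma^{(i)}_S-\kappa,
\]
where $C$ runs over the clusters of $S$. Since $6\delta b\eta=\beta/4$, we have
$\Lambda\succeq(\beta/2)I$. Let $\varphi_\Lambda$ be the centered Gaussian
density with covariance $\Lambda$. With $f_C$ as in \eqref{eq:fC}, define
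\begin{equation}\label{eq:w}
w_i(n,\xi)=Z_i\,\varphi_\Lambda(\xi)\prod_Cf_C(\xi_C)
\qquad(\xi\in\C^S).
\end{equation}
This function is nonnegative by Lemma~\ref{lem:slack}. For $D\subseteq S$,
write $w_i(n,\xi_D)$ for its integral over the coordinates outside $D$.

\begin{lemma}[Consistency]\label{lem:consistent}
The total mass of $w_i(n,\cdot)$ is $\Pp(n_1,\ldots,n_i)$. Moreover, let
$n=(n_1,\ldots,n_{i-1})$ have support $S$, and suppose that $S$ and
$S\cup\{i\}$ are both good. Let $D$ be the union of the clusters of
$S\cup\{i\}$ that do not contain $i$. Then, for almost every $\xi_D$,
\begin{equation}\label{eq:consistent}
\sum_{k\ge0}w_i((n,k),\xi_D)=w_{i-1}(n,\xi_D).
\end{equation}
\end{lemma}

\begin{proof}
For $n=(n_1,\ldots,n_i)$ with good support $S$, let
$Q_n(\alpha)=\prod_j|\alpha_j|^{2n_j}/n_j!$. Since $\kappa$ is block diagonal,
$\prod_Cf_C(\xi_C)=\langle Q_n(\xi+\cdot)\rangle_\kappa$. Thus, for $t$
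supported on $S$,
\begin{align}
\int e^{\ii t^T\xi}w_i(n,\xi)\,d\xi
&=Z_i\,e^{-t^T\Lambda t/2}
\langle Q_n(\cdot+\ii\Lambda t)\rangle_{\Lambda+\kappa}\notag\\
&=e^{t^T\kappa t/2}
\bigl\langle Q_n(\alpha-\ii\kappa t)\,
e^{\ii t^T\alpha-\alpha^TP_i\alpha}\bigr\rangle_\Sigma,
\label{eq:fourier}
\end{align}
where the second equality is \eqref{eq:formal}. At $t=0$ this is
\eqref{eq:counts}, which proves the first assertion.

For the second, take $t$ supported on $D$. By \eqref{eq:online}, $\kappa t$ is
the same vector for $n$ and for every extension $(n,k)$, and it vanishes at
mode $i$. The expressions \eqref{eq:fourier} for $(n,k)$ and for $n$ therefore
differ only by the factor $|\alpha_i|^{2k}e^{-|\alpha_i|^2}/k!$ inside the
bracket. With the factor $e^{-u|\alpha_i|^2}$ in its place, the bracket is
analytic for $|u|<3$. Summing over $k$ evaluates its Taylor series about $u=1$
at the point $u=0$. So the two sides of \eqref{eq:consistent} have the same
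Fourier transform. All the terms are nonnegative and the total masses agree,
so the identity follows.
\end{proof}

\subsection{Sampling the counts}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L=\lceil2\log(m/\varepsilon)\rceil+L_1$, where $L_1$ is a large constant
depending on $\lo,\hi$. List the members of $\mathcal W$ of size at most $L$.
The algorithm maintains the counts drawn so far, their support $S$, and a
vector $\xi\in\C^S$. Initially all three are empty. For $i=1,\ldots,m$, it does
the following.
\begin{enumerate}
\item Compute the clusters of $S\cup\{i\}$, and abort if this set is not good.
Let $C$ be the cluster of $i$, and let $D=S\setminus C$.
\item Erase the coordinates of $\xi$ outside $D$.
\item Choose $n_i=k\in\{0,\ldots,L\}$ with probability
$w_i((n,k),\xi_D)/w_{i-1}(n,\xi_D)$, where $n=(n_1,\ldots,n_{i-1})$. Abort with
the remaining probability.
\item Draw the coordinates of $\xi$ on the clicked modes of $C$ from the
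conditional density $w_i((n,n_i),\xi)/w_i((n,n_i),\xi_D)$.
\end{enumerate}
If the algorithm aborts, it outputs the zero vector.

\emph{Accuracy.}
Call $(n_1,\ldots,n_i)$ \emph{admissible} if, for every $j\le i$, we have
$n_j\le L$ and the set
\[
S^{(j)}=\{l<j:n_l\ge1\}\cup\{j\}
\]
is good. The support of an admissible sequence is empty or is one of the sets
$S^{(j)}$, so it is good. By \eqref{eq:consistent}, step (3) is well defined.
By induction on $i$, the probability of completing $i$ rounds with counts $n$
and vector $\xi$ has density $w_i(n,\xi)$ if $n$ is admissible, and zero
otherwise. By Lemma~\ref{lem:consistent}, the algorithm therefore completes
with each admissible outcome with exactly its true probability. Its error is at
most the $\mathcal P_{\varrho,\eta}$-probability of an inadmissible outcome.

Lemma~\ref{lem:sparse} gives $\Pp(B\subseteq S^{(j)})\le p^{|B|-1}$ and
$\Pp(n_j>L)\le e^{-L}$. By Proposition~\ref{prop:shatter}, the error is at most
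\[
3m^2e^{-L}/p+me^{-L}\le\varepsilon.
\]

\emph{Running time.}
Listing the members and carrying out step (1) take time $e^{O(L)}m^{O(1)}$.
Given $\xi_D$, the part of \eqref{eq:w} that involves the other coordinates is
an explicit Gaussian density times a nonnegative polynomial. This polynomial
has $q\le2L^{11}$ real variables and degree $d\le2L^{12}$, hence at most
$2^{d+q}$ monomials. Its coefficients and its Gaussian integral can be computed
in time $e^{O(d+q)}m^{O(1)}$, which covers step (3).

For step (4), an affine change of variables reduces the problem to sampling
from a standard Gaussian density weighted by a nonnegative polynomial $f$ with
$\E f=1$. Gaussian hypercontractivity gives $\|f\|_2\le e^d\|f\|_1=e^d$
\cite[Theorem~9.22 and Chapter~11]{OD14}. Expand $f$ in orthonormal Hermite
polynomials. Cauchy--Schwarz and Mehler's formula with parameter $1/2$ give
\[
f(x)\le e^d\,2^{d/2}(4/3)^{q/4}e^{\|x\|^2/6}.
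\]
Rejection sampling from $N(0,\frac32I)$ thus takes $e^{O(d+q)}$ trials in
expectation. The total expected time is $e^{O(L^{12})}m^{O(1)}$, as claimed.
\end{proof}

\begin{thebibliography}{QBQG20}

\bibitem[AA13]{AA13}
S.~Aaronson and A.~Arkhipov.
The computational complexity of linear optics.
\emph{Theory Comput.} 9:143--252, 2013.

\bibitem[AB16]{AB16}
S.~Aaronson and D.~J. Brod.
BosonSampling with lost photons.
\emph{Phys. Rev. A} 93:012335, 2016.

\bibitem[AM26]{AM26}
A.~Angrisani and H.~Mhiri.
Polynomial-time classical simulation of boson and fermion sampling under
thermal loss. arXiv:2611.08444, 2026.

\bibitem[AN84]{AN84}
M.~Aizenman and C.~M. Newman.
Tree graph inequalities and critical behavior in percolation models.
\emph{J. Stat. Phys.} 36:107--143, 1984.

\bibitem[Bar21]{Bar21}
A.~Barvinok.
A remark on approximating permanents of positive definite matrices.
\emph{Linear Algebra Appl.} 608:399--406, 2021.

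\bibitem[BMS15]{BMS15}
J.~Balogh, R.~Morris, and W.~Samotij.
Independent sets in hypergraphs.
\emph{J. Amer. Math. Soc.} 28:669--709, 2015.

\bibitem[BT91]{BT91}
J.~Bourgain and L.~Tzafriri.
On a problem of Kadison and Singer.
\emph{J. Reine Angew. Math.} 420:1--43, 1991.

\bibitem[GBA+22]{Gri22}
D.~Grier, D.~J. Brod, J.~M. Arrazola, M.~B. de Andrade Alonso, and N.~Quesada.
The complexity of bipartite Gaussian boson sampling.
\emph{Quantum} 6:863, 2022.

\bibitem[GJ26]{GJ26}
B.~Go and H.~Jeong.
Polynomial-time classical simulation of BosonSampling under any
constant-fraction photon loss. arXiv:2610.27065, 2026.

\bibitem[GOJ25]{GOJ25}
B.~Go, C.~Oh, and H.~Jeong.
Sufficient conditions for hardness of lossy Gaussian boson sampling.
arXiv:2511.07853, 2025.

\bibitem[GRS19]{GRS19}
R.~Garc\'ia-Patr\'on, J.~J. Renema, and V.~Shchesnovich.
Simulating boson sampling in lossy architectures.
\emph{Quantum} 3:169, 2019.

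\bibitem[HKS+17]{Ham17}
C.~S. Hamilton, R.~Kruse, L.~Sansoni, S.~Barkhofen, C.~Silberhorn, and I.~Jex.
Gaussian boson sampling.
\emph{Phys. Rev. Lett.} 119:170501, 2017.

\bibitem[KL26]{KL26}
F.~Koehler and P.~K. Leung.
Anticoncentration of the permanent in Ginibre ensembles.
arXiv:2607.20329, 2026.

\bibitem[Lim26a]{Lim26a}
Y.~Lim.
Classical simulation of lossy Gaussian boson sampling beyond square-root
regime. arXiv:2610.06526, 2026.

\bibitem[Lim26b]{Lim26b}
Y.~Lim.
Boson sampling is fragile to loss. arXiv:2611.01434, 2026.

\bibitem[MLA+22]{Mad22}
L.~S. Madsen et al.
Quantum computational advantage with a programmable photonic processor.
\emph{Nature} 606:75--81, 2022.

\bibitem[MW95]{MW95}
L.~Mandel and E.~Wolf.
\emph{Optical Coherence and Quantum Optics}.
Cambridge University Press, 1995.

\bibitem[OB18]{OB18}
M.~Oszmaniec and D.~J. Brod.
Classical simulation of photonic linear optics with lost particles.
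\emph{New J. Phys.} 20:092002, 2018.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[Pan26]{Pan26}
P.~Pant.
Anticoncentration of complex Gaussian hafnians. arXiv:2609.35019, 2026.

\bibitem[Pis81]{Pis81}
G.~Pisier.
Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[QBQG20]{QBQG20}
H.~Qi, D.~J. Brod, N.~Quesada, and R.~Garc\'ia-Patr\'on.
Regimes of classical simulability for noisy Gaussian boson sampling.
\emph{Phys. Rev. Lett.} 124:100502, 2020.

\bibitem[QCB+22]{Que22}
N.~Quesada et al.
Quadratic speed-up for simulating Gaussian boson sampling.
\emph{PRX Quantum} 3:010306, 2022.

\bibitem[RRC16]{RRC16}
S.~Rahimi-Keshari, T.~C. Ralph, and C.~M. Caves.
Sufficient conditions for efficient classical simulation of quantum optics.
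\emph{Phys. Rev. X} 6:021039, 2016.

\bibitem[RWL25]{RWL25}
J.~Rajakumar, J.~D. Watson, and Y.-K. Liu.
Polynomial-time classical simulation of noisy IQP circuits with constant depth.
In \emph{Proc. SODA}, 2025.

\bibitem[ST15]{ST15}
D.~Saxton and A.~Thomason.
Hypergraph containers.
\emph{Invent. Math.} 201:925--992, 2015.

\bibitem[Tro08a]{Tro08a}
J.~A. Tropp.
Norms of random submatrices and sparse approximation.
\emph{C. R. Math. Acad. Sci. Paris} 346:1271--1274, 2008.

\bibitem[Tro08b]{Tro08b}
J.~A. Tropp.
The random paving property for uniformly bounded matrices.
\emph{Studia Math.} 185:67--82, 2008.

\bibitem[WPG+12]{Wee12}
C.~Weedbrook et al.
Gaussian quantum information.
\emph{Rev. Mod. Phys.} 84:621--669, 2012.

\end{thebibliography}

\end{document}
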